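\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D^*}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathfrak U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
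\newcommand{\Tt}{\widetilde T}

\title[Local Galois representations and Dade's conjecture]{On local Galois representations:\\ finite groups and Dade's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We count representations of Galois groups of $p$-adic fields with values in a finite group, and more generally branched covers of the Fargues--Fontaine curve, in terms of the defects of irreducible characters. We show that the count is governed, block by block, by $p$-local subgroups. This proves Dade's ordinary conjecture for all finite groups and all primes.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $p$ be a prime and let $\Gamma_F$ be the absolute Galois group of a finite extension $F$ of $\Qp$. Pa\v{s}k\={u}nas and Quast determine in \cite{defT} the deformation rings of representations of $\Gamma_F$ with values in generalised tori, and use this in \cite{defG} to treat generalised reductive groups. The size of these rings is dictated by Tate's Euler--Poincar\'e characteristic formula. For a finite abelian group $G$ with $\mu_{|G|}\subset F$ this formula amounts to
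$$|\Hom(\Gamma_F,G)|=|G|^2\cdot |G|_p^{[F:\Qp]}.$$
We prove a version of it for every finite group $G$, such as the group of points of a generalised reductive group in a finite ring. The right hand side becomes a sum over characters. Since the image of wild inertia is a normal $p$-subgroup of the image of $\Gamma_F$, the left hand side is $p$-local. By allowing branch points we are able to compare the two sides one block at a time, and this leads to our main result.

For $\chi\in\Irr(G)$ let $c_\chi=|G|/\chi(1)$. The \emph{defect} $d_p(\chi)$ is the $p$-adic valuation of $c_\chi$. A \emph{$p$-chain} of length $|\mathbf P|=n$ is a chain $\mathbf P=(1=P_0<P_1<\dots<P_n)$ of $p$-subgroups of $G$, and we write $G_{\mathbf P}$ for its normaliser. If $B$ is a $p$-block of $G$ then $k_d(G_{\mathbf P},B)$ denotes the number of irreducible characters of $G_{\mathbf P}$ of defect $d$ whose block induces to $B$.

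\begin{thm}\label{intro_A}
Let $G$ be a finite group and let $B$ be a $p$-block of $G$ of positive defect. Then for every $d\ge 0$
$$\sum_{\mathbf P}(-1)^{|\mathbf P|}\,k_d(G_{\mathbf P},B)=0,$$
where $\mathbf P$ runs over the conjugacy classes of $p$-chains of $G$.
\end{thm}

This is Dade's ordinary conjecture \cite[Conjecture 6.3]{dade}. It was known for $p$-solvable groups \cite{robinson} and for many particular families of groups and blocks, and Sp\"ath has reduced it to a stronger statement on quasi-simple groups \cite{spaeth}. We do not use the classification of finite simple groups.

\begin{remar}
Summing over $d$ gives the Kn\"orr--Robinson form \cite{KR} of the blockwise Alperin weight conjecture, which is the theorem of the recent preprint \cite{openai}. We thus obtain a second proof of it. We do not prove the projective or the equivariant forms of Dade's conjecture.
\end{remar}

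Let $X$ be the Fargues--Fontaine curve of $F$ over an algebraically closed perfectoid field. Its fundamental group is $\Gamma_F$. Assume that $\mu_{|G|}\subset F$ and fix a generator of this group. We will see that a $G$-torsor $T$ on the complement of classical points $x_1,\dots,x_n$ has a local monodromy class $g_i(T)$ at each $x_i$, and that there are only finitely many such torsors up to isomorphism. For central elements $z_i=\sum_g z_i(g)g$ of the group algebra we let
\begin{equation}\label{def_Z}
Z_X(z_1,\dots,z_n)=\sum_T \frac{1}{|\Aut T|}\prod_{i=1}^n z_i(g_i(T)).
\end{equation}
We write $\omega_\chi$ for the central character of $\chi$.

\begin{thm}\label{intro_B}
Let $e$ be a multiple of $|G|$. Suppose that $F$ is obtained from a $p$-adic field containing $\mu_{2e}$ by adjoining a $2e$-th root of a uniformiser. Then
$$Z_X(z_1,\dots,z_n)=\sum_{\chi\in\Irr(G)}p^{[F:\Qp]\,d_p(\chi)}\prod_{i=1}^n\omega_\chi(z_i).$$
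In particular, $|\Hom(\Gamma_F,G)|=|G|\sum_{\chi}p^{[F:\Qp]\,d_p(\chi)}$.
\end{thm}

For a compact Riemann surface of genus $g$ the same formula holds with $c_\chi^{2g-2}$ in place of the power of $p$, and goes back to Frobenius. Homomorphisms from $\Gamma_F$ to a $p$-group were counted in terms of characters by Yamagishi \cite{yamagishi}.

\begin{thm}\label{intro_C}
Let $H$ be a finite group with $O_p(H)=1$, assume that $\mu_{|H|}\subset F$, and let $b\ge 1$. If $N$ is a sufficiently large power of $p$ then for every multiset of $N$ conjugacy classes of $p$-singular elements of $H$, the number of connected $H$-torsors on $X\setminus\{x_1,\dots,x_N\}$ with this multiset of local monodromies is divisible by $p^b$.
\end{thm}

The closest earlier work is \cite{openai}, which proves the analogue of Theorem \ref{intro_C} for a Riemann surface of genus one and deduces the weight conjecture from it. We take two ideas from there. The first is to obtain divisibility by excluding small orbits of a $p$-group. The second is the passage from divisibility to blocks through high powers of a central element with $p$-singular support. In genus one every character has weight $1$, so defects are invisible. The proof in \cite{openai} rests on differentials and on curves of large index. Neither is available for $X$, and we use no result of that paper.

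\subsection{Counting covers}
We first show that covers of $X$ behave like covers of a surface when branch points move and collide. This gives Theorem \ref{intro_B} with an unknown exponent $\alpha_p(\chi)$ in place of $d_p(\chi)$.

We identify this exponent by a global argument. The Galois group of a cyclotomic field permutes the $G$-covers of a certain cyclic cover of $\PP^1$, and the determinant of this action is an abelian character. We compute its value on a root of unity at each place, using the Fargues--Fontaine curve of that place. Artin reciprocity then yields
$$\prod_p p^{\alpha_p(\chi)}=c_\chi.$$
The use of determinants is a form of Gauss's lemma on power residues, and is close in spirit to Clausen's product formula \cite{clausen}. The local computation is modelled on Fargues' proof of local class field theory \cite{fargues}.

\subsection{Separating the blocks}
The skeleton of $X$ is a circle. To prove Theorem \ref{intro_C} we place $N$ generic branch points at equal distances around it. A cover with a small orbit under automorphisms of the base field is almost invariant under rotation, so its sheets are already connected to each other over very short arcs. We then move one branch point. An energy estimate shows that the resulting monodromy at a point of the skeleton is nearly the same $p$-group on all sheets. As $O_p(H)=1$ it must be trivial. On the other hand, the maximum principle shows that the motion of a $p$-singular branch point is always felt on the skeleton.

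\subsection{Overview by section}
Section \ref{sec_covers} treats limits and families of covers of $X$. In Section \ref{sec_count} we define the exponents $\alpha_p(\chi)$, and in Section \ref{sec_rec} we identify them and prove Theorem \ref{intro_B}. Section \ref{sec_div} proves Theorem \ref{intro_C} and depends only on Section \ref{sec_covers}. We deduce Theorem \ref{intro_A} in Section \ref{sec_blocks}.

\subsection{Notation}
Let $\pi$ be a uniformiser of $F$, let $\mathbb F_q\subset k=\overline{\mathbb F}_p$ be its residue field, and let $W$ denote $\OO_F$-Witt vectors. The letter $C$ stands for an algebraically closed perfectoid field over $k$, with valuation $v$ and absolute value $\exp(-v)$. The integer $e$ is a multiple of $|G|$, and $\ee_\chi$ is the central idempotent of $\chi$.

We use the following facts from \cite{FF} and \cite{fargues}. If $S$ is a perfectoid space over $k$ then the adic curve $X_S$ has the same \'etale site as $\Div^1\times S$. Both $X_C$ and $\Div^1$ have fundamental group $\Gamma_F$. The non-zero sections of $\OO(1)$ form an $F^\times$-torsor over $\Div^1$. It is the Lubin--Tate torsor $\Spd k(\!(z^{1/p^\infty})\!)$, on which $\gamma\in F^\times$ acts by $z\mapsto[\gamma](z)$, for the Lubin--Tate group attached to $\pi z+z^q$. A classical point of $X_C$ has a local equation $\xi=\pi-[a]$ with $0\ne a\in\mm_C$, and its residue field is an untilt of $C$. We normalise valuations on the curve by $v([c])=v(c)$.

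\section{Covers of the curve}\label{sec_covers}

In this section $F$ need not contain any roots of unity.

\subsection{A uniform bound}
Let $a,\alpha\in\mm_C$ with $\alpha\neq0$ and either $a=0$ or $|\alpha|<|a|$. Put $u=(\pi-[a])/[\alpha]$. A \emph{chart} is an affinoid
$$V=\{|u|\le 1,\ |u-[c_j]|\ge|\gamma_j| \text{ for } 1\le j\le h\},$$
where $c_j,\gamma_j\in\OO_C$, $|\gamma_j|>\max(|a|,|\alpha|)$, and $c_1=0$ if $a=0$. Every compact domain of $X_C$ defined by distances to finitely many classical points is covered by the interiors of finitely many charts, which may be taken inside a given neighbourhood. Let $R=\OO(V)$, let $w_j=[\gamma_j]/(u-[c_j])$, and let $\mathcal A$ be the image of $W(\OO_C)\langle u,w_1,\dots,w_h\rangle$ in $R$. All norms are spectral norms.

\begin{lem}\label{uniform}
There is $\kappa>0$, depending only on $|G|$ and a lower bound for $\prod_j|\gamma_j|$, such that the following hold:
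\begin{enumerate}
\item every $f\in R$ with $|f|\le\kappa$ lies in $\mathcal A$;
\item if $R'$ is the algebra of a $G$-torsor on $V$ then for every finite set of classical points there is $f\in R'$ with $|f|\le1$, whose discriminant has absolute value at least $\kappa$ at these points.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $W(\OO_C\langle u^{1/p^\infty}\rangle)/(\pi-[a]-[\alpha u])$ is integral perfectoid. It is topologically free over $W(\OO_C)\langle u\rangle/(\pi-[a]-[\alpha]u)$ on the $u^r$ with $r\in\ZZ[1/p]\cap[0,1)$. The elements $u-[c_j]$ and $[u-c_j]$ agree modulo $\pi$, and $|\pi|<|\gamma_j|$ on $V$. Hence $R_\infty=\widehat\bigoplus_r Ru^r$ is the ring of the perfectoid rational domain $|[u-c_j]|\ge|\gamma_j|$. By \cite[Lemma 6.4]{perfectoid}, applied to the tilt, $R_\infty^\circ$ is almost obtained by adjoining the $p$-power roots of $\tilde w_j=[\gamma_j]/[u-c_j]$ and completing. The ring $\widehat\bigoplus_r\mathcal Au^r$ contains $\tilde w_j$, and so it contains
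$$[\gamma_j]\tilde w_j^r=\tilde w_j[\gamma_j]^r[u-c_j]^{1-r}.$$
Thus it contains all $f\in R_\infty$ with $|f|\le\kappa_0:=\frac12\prod_j|\gamma_j|$. This proves (1), and shows that the coefficients of $f=\sum f_ru^r$ satisfy $|f_r|\le\kappa_0^{-1}|f|$. Multiplying by powers of a function which peaks at a Shilov point $\eta$ of $V$, we obtain the same inequality for the norms over $\eta$.

Let $f=\sum f_ru^r\in R'\otimes_RR_\infty$ with $|f|\le1$. By the above $|\Tr(f_rf')|_\eta\le\kappa_0^{-1}|f'|_\eta$ for all $f'\in R'$, and hence for all $f'\in R'\otimes_R\mathcal H(\eta)$. Let $y$ lie over $\eta$, with local degree $n_y$, and suppose that $f_r(y)\ne0$. Taking $f'$ to be $1/f_r$ at $y$ and $0$ at the other points over $\eta$ gives $|f_r(y)|\le\kappa_0^{-1}|n_y|_\eta^{-1}$. As $n_y$ divides $|G|$, the $f_r$ are bounded in terms of $\kappa_0$ and the norm of $1/|G|$.

By almost purity, for each classical point $y$ of the torsor and each $1\ne g\in G$ there is such an $f$ with $|gf-f|\ge1/2$ at a point above $y$. The same inequality then holds at $y$ for some $f_r$. A general linear combination of finitely many $f_r$, with Teichm\"uller coefficients from $k$, satisfies any given finite set of these inequalities. Rescaling it gives (2).
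\end{proof}

Here and below the dependence of $\kappa$ on $|G|$ includes the norm of $1/|G|$ on $V$. This norm is bounded when $v(\pi)$ is bounded on $V$, as it will be in every application.

\subsection{Limits}
Let $(C_i)_{i\in I}$ be a family of fields and let $\UU$ be an ultrafilter on $I$. Let $C_\UU$ be the field of bounded sequences modulo those tending to $0$ along $\UU$. We consider charts $V_i$ of $X_{C_i}$, with $h$ fixed and the $v(\gamma_j)$ bounded, of two kinds:
\begin{enumerate}
\item[(I)] the parameters converge to those of a chart of $X_{C_\UU}$;
\item[(II)] $a$ converges to a non-zero element of $\mm_{C_\UU}$ and $\alpha$ converges to $0$.
\end{enumerate}
In case (II) the function $\pi-[a]=[\alpha]u$ tends to $0$. The limit of the $V_i$ is then defined to be the affinoid given by the same inequalities in the $u$-line over the untilt $\pi=[a]$ of $C_\UU$. Let $Z$ be a finite union of limits of charts, either in $X_{C_\UU}$ or in such a line. A \emph{family of torsors near $Z$} is a family of $G$-torsors, given for $\UU$-almost all $i$, on finite unions of charts whose limit is a neighbourhood of $Z$. We allow this neighbourhood to shrink.

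\begin{prop}\label{montel}
Passage to the limit is an equivalence between families of torsors near $Z$ and germs of $G$-torsors along $Z$.
\end{prop}

\begin{proof}
Let $f_i\in\OO(V_i)$ be uniformly bounded. By Lemma \ref{uniform}(1) the $f_i$ are power series in $u$ and the $w_j$ with bounded coefficients. These converge uniformly in $i$ on $|u|,|w_j|\le\rho<1$, so the limits of the coefficients define a function $\lim f_i$ on the interior of the limit chart. The map $\lim$ is a ring homomorphism with dense image. It commutes with evaluation at classical points, and hence with norms on smaller charts. If $\lim f_i$ is a unit on a smaller chart then the $f_i$ have uniformly bounded inverses there.

The assertion is local on $Z$. Given a family of torsors, Lemma \ref{uniform}(2) provides bounded elements whose discriminants have a non-zero limit. This limit has finitely many zeros on a smaller chart, and a second application of the lemma takes care of them. So locally the algebras have the form $\OO[T]/(P_i)$, where the monic polynomials $P_i$ and the inverses of their discriminants are bounded. The limit is defined to be $\OO[T]/(\lim P_i)$. Locally every finite \'etale algebra on the limit curve arises in this way, by density and Hensel's lemma.

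A morphism between two such algebras is given by a polynomial, whose coefficients are bounded by Lagrange interpolation. So morphisms have limits. Conversely, a morphism between the limits can be approximated by polynomials, and Hensel's lemma corrects these uniquely to morphisms for almost all $i$.
\end{proof}

We will combine this with L\"utkebohmert's theorem \cite{lutke}: over a complete field of characteristic $0$, every finite \'etale analytic cover of an algebraic curve is algebraic. We call a torsor on an annulus around $\xi=0$ \emph{Kummer} if it is trivialised by adjoining $\xi^{1/e}$. By Hensel's lemma $\mu_e$ is split on small discs, and there Kummer torsors are classified by their monodromy in $G$, up to conjugation.

\begin{lem}\label{neck}
Normalise $v(a)=1$. There is a constant $L$, depending only on $F$ and $G$, such that for $1<d_1<d_2\le\infty$ every $G$-torsor on $d_1<v(\xi)<d_2$ is Kummer on $d_1+L<v(\xi)<d_2-L$. Moreover, every $G$-torsor on the disc $v(\xi)\ge d_1$ is trivial on $v(\xi)\ge d_1+L$.
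\end{lem}

\begin{proof}
It is enough to treat subannuli of length one, as their Kummer covers are connected and the trivialisations can be glued. A sequence of counterexamples with $L\to\infty$ has a limit of type (II), which is a torsor on the analytic multiplicative group. This is algebraic and hence Kummer, contradicting Proposition \ref{montel}. A Kummer torsor on a punctured disc which extends over the centre is trivial, and this gives the last assertion.
\end{proof}

Taking $G$ to be a symmetric group, we see that the lemma applies to all covers of bounded degree. For a tuple $x$ of distinct classical points let $\Cov(x)$ be the groupoid of $G$-torsors on $X_C\setminus x$.

\begin{prop}\label{collide}
Let $x^{(i)}$ be $n$-tuples of distinct points of $X_{C_i}$, converging along $\UU$.
\begin{enumerate}
\item If the limit $x$ consists of distinct points then $\prod_\UU\Cov(x^{(i)})\cong\Cov(x)$.
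\item Suppose that one group of points has a common limit $x_\infty$, the remaining limits being distinct, and that the points of this group have distinct limits in a coordinate $u$ of type $\mathrm{(II)}$. Then $\prod_\UU\Cov(x^{(i)})$ is the groupoid of pairs of torsors, on $X_{C_\UU}$ and on $\PP^1$ with the limit points and $\infty$ removed, together with an isomorphism between their Kummer torsors at $x_\infty$ and at $\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{neck} all torsors are Kummer on punctured discs of uniform size around the points. In (2) they are also Kummer on the long annulus between the two parts. Apply Proposition \ref{montel} to the remaining compact domains and glue.
\end{proof}

In case (2) we say that $X$ degenerates to $X$ with a \emph{bubble} attached at a node. The equivalences are compatible with isometric automorphisms of the fields $C_i$. Applying the proposition to a wreath product $G\wr A$ gives the same statement for $G$-torsors on an $A$-cover of $X$ whose branch points collide.

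\subsection{Families}
Let $\Conf_n\subset(\Div^1)^n$ be the locus of distinct points.

\begin{thm}\label{hurwitz}
The groupoid $\Cov(x)$ is finite and does not change when $C$ is enlarged. The v-stack on $\Conf_n$ of $G$-torsors on $X_S\setminus x$ is locally constant, and so are the local monodromies.
\end{thm}

\begin{proof}
Let $C\subset C'$. After pulling back along the Lubin--Tate torsor, morphisms of torsors become invariant sections of a finite \'etale cover of a rigid curve. Such sections are the same over $C$ and $C'$, so base change is fully faithful.

Let $T$ be a torsor over $C'$. By Lemma \ref{neck} it is determined by its restriction to a quasi-compact domain. Now $\Spa C'$ is a cofiltered limit of perfections of connected affinoids over $C$. By \cite[Proposition 11.23]{diamonds} the restriction of $T$, with its Kummer structure near the boundary, spreads out over one of them, say $Z$. Choose $z_0\in Z(C)$. By Proposition \ref{collide}(1) the set of Berkovich points $z$ with $T_z\cong T_{z_0}$ and its complement are both stable under ultralimits, and hence closed. Thus $T$ is the base change of $T_{z_0}$. Taking $C'$ to be an ultrapower of $C$ we see that $\Cov(x)$ is equivalent to its own ultrapower, so it is finite.

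Locally for the v-topology we may assume that $S$ is a product of points, defined by a ring $\prod_iC_i^+$. Its connected components correspond to ultrafilters and have residue fields $C_\UU$. The finitely many objects and morphisms over $C_\UU$ spread out as above to an open and closed neighbourhood, and we extend them over the punctured discs as Kummer torsors. By Proposition \ref{collide}(1), after shrinking the neighbourhood they give all the objects and morphisms over each $C_i$ in it. They then do so over each ultrafilter, and so over each geometric point. Finally, an isomorphism between two families at a geometric point spreads to an \'etale neighbourhood on a quasi-compact domain. It extends uniquely over the punctured discs in each fibre, and hence in the family.
\end{proof}

In particular, isomorphism classes of torsors form a finite \'etale cover of $\Conf_n$. Torsors trivialised at an additional point have no automorphisms, and their moduli space carries a universal torsor. The space $\Conf_n$ is connected, being an iterated fibration in punctured curves. We will need the following form of Drinfeld's lemma.

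\begin{cor}\label{drinfeld}
The map $\pi_1(\Conf_n)\to\Gamma_F^n$ is surjective. Its kernel is the closed normal subgroup generated by the local monodromy groups of one point moving around another.
\end{cor}

\begin{proof}
Applying Theorem \ref{hurwitz} to the groups $S_{d-1}\subset S_d$ shows that the fibrewise sections of a finite \'etale cover of $\Conf_{n+1}$ form a finite \'etale cover of $\Conf_n$. Hence a connected cover with a section over one fibre is pulled back from $\Conf_n$. This means that
$$\pi_1(X_C\setminus x)\to\pi_1(\Conf_{n+1})\to\pi_1(\Conf_n)\to1$$
is exact. Dividing by the local monodromy groups replaces the first term by $\Gamma_F$, which maps isomorphically to the last factor of $\Gamma_F^{n+1}$. The assertion follows by induction.
\end{proof}

\section{The count}\label{sec_count}

Assume that $\mu_e\subset F$ and fix a generator. We define $Z_Y$ by \eqref{def_Z} also when $Y$ is a branched cover of $X$ or an algebraic curve. If $Y$ is a connected curve of genus $g$ over an algebraically closed field of characteristic $0$ then Frobenius' formula reads
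\begin{equation}\label{frobenius}
Z_Y(z_1,\dots,z_n)=\sum_\chi c_\chi^{2g-2}\prod_i\omega_\chi(z_i).
\end{equation}
By Proposition \ref{collide} the count for a degenerating curve is obtained from the counts for its parts by inserting at the two branches of each node the element
\begin{equation}\label{glue}
|G|\sum_{\mathcal K}|\mathcal K|^{-1}\,\widehat{\mathcal K}\otimes\widehat{\mathcal K^{-1}}=\sum_\chi c_\chi^2\,\ee_\chi\otimes\ee_\chi,
\end{equation}
where $\mathcal K$ runs over conjugacy classes and $\widehat{\mathcal K}$ is the class sum. Let $a_F(\chi):=Z_X(\ee_\chi)\in\QQ(\mu_e)$. The count does not depend on the position of the points, by Theorem \ref{hurwitz}. Moving all of them into one bubble gives
\begin{equation}\label{fusion}
Z_X(z_1,\dots,z_n)=\sum_\chi a_F(\chi)\prod_i\omega_\chi(z_i),\qquad \frac{|\Hom(\Gamma_F,G)|}{|G|}=\sum_\chi a_F(\chi).
\end{equation}

We call $F'/F$ a \emph{Kummer tower} if it is a tower of extensions of prime degree, each obtained by extracting an $r$-th root over a field containing $\mu_r$. As $\Gamma_F$ is prosolvable, every finite extension lies in a Kummer tower.

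\begin{lem}\label{kummer}
If $F'/F$ is a Kummer tower then $a_{F'}(\chi)=a_F(\chi)^{[F':F]}$.
\end{lem}

\begin{proof}
We may assume that $F'=F(u^{1/r})$ has degree $r$ and $\mu_r\subset F$. Fix a non-zero section $t_2$ of $\OO(1)$ and consider the covers $y^r=t_1/t_2$, as $t_1$ runs over the connected space of sections outside $Ft_2$. Insert $\ee_\chi$ at one of the two ramification points. The count is constant in this family. As $t_1\to ut_2$ the cover degenerates to the curve of $F'$, joined to a curve of genus zero at $r$ nodes. So the count is $c_\chi^{2r-2}a_{F'}(\chi)$. As $t_1\to t_2$ we get $r$ copies of $X$ instead, and the count is $c_\chi^{2r-2}a_F(\chi)^r$.
\end{proof}

\begin{lem}\label{polynomial}
There is a polynomial $\Phi_G$ over $\QQ(\mu_e)$ with $\Phi_G(1)=|\Irr(G)|$, such that $|\Hom(\Gamma_F,G)|=|G|\cdot\Phi_G(p^{[F:\Qp]})$ for all $F$ containing $\mu_{4pe}$.
\end{lem}

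\begin{proof}
Let $n=[F:\Qp]$, which is even. By \cite{JW} for odd $p$ and \cite{diekert} for $p=2$, the group $\Gamma_F$ is generated by $\sigma,\tau,x_0,\dots,x_n$, subject to the condition that the normal closure of the $x_i$ is pro-$p$ and to the relations
$$\tau^\sigma=\tau^q,\qquad x_0^\sigma=((x_0\tau)_p)^{g}\,x_1^{p^s}[x_1,x_2]\cdots[x_{n-1},x_n].$$
Here $(\cdot)_p$ is the pro-$p$ part of an element, $\mu_{p^s}$ is the group of $p$-power roots of unity in the maximal tame extension, and $\sigma$ acts on it by the exponent $g$. Since $\mu_e\subset F$, in $G$ these relations say that $\tau$ is a $p'$-element commuting with $\sigma$, and that the product of the commutators is $w=(x_0\tau)_p^{-1}x_0^\sigma$.

Fix $\sigma$ and $\tau$, and let $P$ run over the $p$-subgroups that they normalise. Define integers $m(P)$ by $\sum_{P\supseteq P_0}m(P)=1$ for every such $P_0$. By Frobenius' formula the number of choices for the $x_i$ is
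$$\sum_Pm(P)\sum_{x_0\in P}\ \sum_{\theta\in\Irr(P)}c_\theta^{\,n-1}\theta(w).$$
This is a polynomial in $p^n$, and summing over $\sigma,\tau$ defines $|G|\Phi_G$.

At $n=0$ the inner sum is $1$ if $w=1$ and $0$ otherwise. So $|G|\Phi_G(1)$ counts triples $(\sigma,\tau,x_0)$ with $w=1$, such that the conjugates of $x_0$ under $\langle\sigma,\tau\rangle$ generate a $p$-group $P$. In the Frattini quotient of $P$ the element $(x_0\tau)_p$ is fixed by $\tau$. Hence $\tau$ acts trivially on this quotient, and so on $P$. Then $w=1$ says that $\sigma$ commutes with $x_0$. Thus the triples correspond to commuting pairs $(\sigma,x_0\tau)$, of which there are $|G|\cdot|\Irr(G)|$.
\end{proof}

\begin{prop}\label{exponent}
There is an integer $\alpha_p(\chi)\ge0$, independent of $F$, such that $a_F(\chi)$ is a root of unity times $p^{[F:\Qp]\alpha_p(\chi)}$. If $G$ is cyclic or $p\nmid|G|$ then $\alpha_p(\chi)=d_p(\chi)$.
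\end{prop}

\begin{proof}
Choose an odd prime $r\ne p$ with $r\equiv1\pmod e$, at which all non-zero $a_F(\chi)$ are units. Choose a Kummer tower over $F$ which contains $\mu_{4per}$ and has degree $n_0$ divisible by $r-1$. Adjoining $r$-power roots of a uniformiser, and using \eqref{fusion} and the two lemmas, we find that
$$\sum_{a_F(\chi)\ne0}a_F(\chi)^{n_0t}=\Phi_G(p^{[F:\Qp]n_0t})$$
for all powers $t$ of $r$. Both sides are analytic functions of $t\in\ZZ_r$, so they agree for all integers $t$. Putting $t=0$ shows that no $a_F(\chi)$ vanishes. Linear independence of exponentials then gives the required shape of $a_F(\chi)$.

A Kummer tower over $F$ is also a Kummer tower over each intermediate field, so the exponent does not change when $F$ is enlarged. Changing the generator of $\mu_e$ replaces $a_F(\chi)$ by a Galois conjugate, which has the same exponent. If $G$ is cyclic then $\Phi_G(p^n)=|G|\cdot|G|_p^n$ by Kummer theory, and if $p\nmid|G|$ then $\Phi_G$ is constant.
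\end{proof}

\section{Reciprocity}\label{sec_rec}

In this section we show that $\alpha_p(\chi)=d_p(\chi)$. We fix $\chi$ and write $c=c_\chi$. We will compare $(G,\chi)$ with the pair $(G',\chi')$, where $G'=\ZZ/c$ and $\chi'$ is trivial, so that $c_{\chi'}=c$. Choose an odd prime $\ell\equiv1\pmod e$ and embed $\QQ(\mu_e)$ in $\QQ_\ell$. By Proposition \ref{exponent}
$$\rho_F:=a_F(\chi)/a_F(\chi')$$
is an $\ell$-adic unit. The case $p=\ell$ is allowed.

\subsection{Determinants}
Let $A$ be a cyclic group of $\ell$-power order $m$ and let $\Lambda$ be a profinite group. Write $R(-)$ for the ring of virtual complex representations with finite image, tensored with $\ZZ_\ell$. For $V\in R(\Lambda\times A)$ define a homomorphism
$$D_V:\Lambda\to R(A)\otimes\mu_{\ell^\infty},\qquad \gamma\mapsto\sum_\psi[\psi]\otimes\det(\gamma\mid V_\psi)_\ell,$$
where $V_\psi$ is the $\psi$-isotypic part for $A$ and the subscript denotes the $\ell$-primary part. We write the target additively. Then $D_{VV'}=V|_A\cdot D_{V'}+V'|_A\cdot D_V$. The ring $R(A)$ is local, so if $\dim V$ is a unit we may put $\lambda_V=(V|_A)^{-1}D_V$. We have $\lambda_{VV'}=\lambda_V+\lambda_{V'}$, and $\lambda_V(\gamma)$ depends only on the character of $V$ on $\langle\gamma\rangle\times A$. In computing it we may, and always will, replace $\gamma$ by its $\ell$-primary part in the finite permutation groups under consideration.

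For $\rho\in\ZZ_\ell^\times$ there is an element $U(\rho)\in R(A)$ with character $s\mapsto\rho^{m/\ord s}$. For a positive integer $\rho$ it is the permutation representation on maps $A\to\{1,\dots,\rho\}$, and in general it is defined by continuity. We view it in $R(A\times A)$ through the multiplication map.

Let $Y$ be a connected $A$-cover of $X$ or of $\PP^1$, let $\Sigma\subset Y$ be an unramified fibre, and let $\Lambda\times A$ act on $\Sigma$ and on the set of $G$-torsors on $Y\setminus\Sigma$. Given a class function $w:G\to\ZZ_{\ge0}$, consider torsors $T$ with a label in $\{1,\dots,w(g_y(T))\}$ at each $y\in\Sigma$. Weighting each orbit of labelled torsors by $1/|\Aut T|$ gives an element of $R(\Lambda\times A)$, which depends polynomially on $w$. By continuity we may take $w=\ee_\chi$. We obtain $V_\chi\in R(\Lambda\times A)$ with character
$$\gamma\mapsto\sum_{\gamma T\cong T}\frac1{|\Aut T|}\prod_{y\in\Sigma/\gamma}\ee_\chi(g_y(T)).$$

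\begin{lem}\label{traces}
Let $\gamma$ be a semilinear automorphism of $(Y,\Sigma)$ acting with $\ell$-power order.
\begin{enumerate}
\item If $\gamma$ acts on torsors in the same way as $s\in A$ then its trace on $V_\chi$ is $Z_{Y/s}(\ee_\chi,\dots,\ee_\chi)$.
\item If $Y$ degenerates compatibly with $\gamma$ then the trace is computed from the traces on the parts by \eqref{glue}, with one node for each $\gamma$-orbit of nodes.
\end{enumerate}
\end{lem}

\begin{proof}
Frame the torsors on the Kummer covers of a non-empty $\gamma$-stable set $\Sigma'$ of annuli, around punctures or nodes. The group $G^{\Sigma'}$ acts transitively on the framed forms of $T$, with stabiliser $\Aut T\subset G$. If $\gamma$ fixes $T$ then by Glauberman's lemma it fixes a framed form, and $G^{\Sigma'/\gamma}$ is transitive on the fixed ones. It acts on $\Aut T$ through conjugation by an element of $G$, and hence trivially, as $\ell\nmid|G|$. So the trace is $|G|^{-|\Sigma'/\gamma|}$ times the weighted number of fixed framed torsors. We use this description also for disconnected parts.

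A torsor framed at all nodes is a pair of framed torsors with inverse monodromies, which gives (2). A framed torsor is rigid, so if it is fixed by $s$ then it descends uniquely to $Y/s$. Local monodromies on $Y$ and $Y/s$ agree because $\ell\equiv1\pmod e$. This gives (1).
\end{proof}

\subsection{A family of cyclic covers}
Suppose that $\mu_{\ell^\infty}(F)=\mu_{m_0}$ with $\ell\le m_0<m$. Let $E=F(\mu_m)$ and $A=\mu_m(E)$. The extension $E/F$ is cyclic of degree $n=m/m_0$, with a generator $\sigma$ acting on $\mu_m$ by the exponent $b=1-m_0$. We have $b^n-1=mr$ with $r$ prime to $\ell$.

Let $\NN$ be the line bundle $\OO(1)$ on the curve $X\otimes_FE$ of $E$. It comes from an isocrystal of rank one, so we may fix an isomorphism $\sigma^*\NN\cong\NN$ over $k$. A product $f=t_1\cdots t_{m_0}$ of sections of $\NN$ is then a section of $\NN^{\sigma-b}=\sigma^*\NN\otimes\NN^{-b}$. We use Kummer descent as in \cite{saltman}. The equations
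\begin{equation}\label{cover}
y^m=\prod_{i=0}^{n-1}\sigma^i(f)^{b^{n-1-i}},\qquad \sigma(y)=y^bf^{-r},
\end{equation}
with $y$ in $\NN^{-r}$, define a cover of $X\otimes_FE$ with a descent datum commuting with $A$. So they define an $A$-cover $Y_f\to X$. If $f=t^{\sigma-b}$ for a section $t$ of $\NN$ then $Y_f$ is split, with the section $y=t^{-r}$.

Let $\mathcal P$ be the space of tuples $(x_0,t_1,\dots,t_{m_0})$, where $x_0\in\Div^1$ and the $t_i$ are non-zero sections of $\NN$, such that $x_0$ and the images in $X$ of the zeros of the $t_i$ are distinct. Then $Y_f$ is totally ramified at these $m_0$ images. We let $\Sigma$ be the fibre over $x_0$. The group
$$J=\{(u_1,\dots,u_{m_0},w)\in(E^\times)^{m_0+1}: u_1\cdots u_{m_0}=w^{\sigma-b}\}$$
acts on the family by $t_i\mapsto u_it_i$ and $y\mapsto w^{-r}y$. The map $J\to(E^\times)^{m_0}$ is open with finite kernel and cokernel, and $\mathcal P/(E^\times)^{m_0}$ is a connected finite \'etale cover of $\Conf_{m_0+1}$. Let $\Lambda=\pi_1([\mathcal P/J])$. By Corollary \ref{drinfeld} and Lubin--Tate theory, the quotient of $\Lambda$ by the local monodromy groups of collisions is
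\begin{equation}\label{quotient}
\Gamma_F\times\bigl(\Gamma_E^{m_0}\times_{(\widehat{E^\times})^{m_0}}\widehat J\,\bigr).
\end{equation}
By Theorem \ref{hurwitz}, applied to $G\wr A$, the family defines $V_\chi\in R(\Lambda\times A)$, and similarly it defines $V_{\chi'}$.

\begin{lem}\label{count_Y}
Let $s\in A$ and $d=m/\ord s$. With any punctures away from the ramification points we have
$$Z_{Y_f/s}(z_1,z_2,\dots)=\sum_{\psi\in\Irr(G)}a_F(\psi)^d\,c_\psi^{m_0(d-1)}\prod_i\omega_\psi(z_i).$$
\end{lem}

\begin{proof}
The count is constant in the connected family. Let $t_i\to t$ for $i<m_0$ and $t_{m_0}\to\sigma t$, and move all punctures into the resulting bubble. Then $f\to t^{\sigma-b}$, so $Y_f/s$ degenerates to $d$ copies of $X$, each attached at one node to a connected curve with $2g-2=-2d+m_0(d-1)$. Now use \eqref{frobenius}, \eqref{glue} and \eqref{fusion}.
\end{proof}

Thus $V_\chi$ and $V_{\chi'}$ have unit dimension, and $V_\chi|_A=U(\rho_F)\cdot V_{\chi'}|_A$. We put $\lambda=\lambda_{V_\chi}-\lambda_{V_{\chi'}}$. On deck transformations $\lambda$ agrees with $\lambda_{U(\rho_F)}$.

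\begin{prop}\label{factor}
The character $\lambda$ factors through \eqref{quotient}. There it is the sum of a character $\lambda_0$ of $\Gamma_F$ and a character of the coordinate $w$.
\end{prop}

\begin{proof}
Consider a collision of two points, with all other data and the limit defined over a field $C_0$. The local monodromy group is the limit of the absolute Galois groups of the Gauss points of shrinking discs. So an element $\gamma$ of it is represented by automorphisms over $C_0$ of geometric points approaching the collision, corrected by elements of $J$ tending to $1$.

The cover degenerates to $Y_1\cup Y_2$, with $Y_1$ over $X$ and $Y_2$ over the bubble. The curve $Y_1$ is defined over $C_0$, and $\gamma$ acts trivially on its torsors by Theorem \ref{hurwitz}. The connected curve $Y_2$ lies over a line with three marked points, so it and its torsors are defined over the untilt of $C_0$. Hence $\gamma$ acts on them as some $s_2\in A$ fixing the nodes. By Lemma \ref{traces} the trace of $(\gamma^j,s)$ is the count for $Y_1/s\cup Y_2/ss_2^j$.

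Let $g$ and $g'$ be the genera of $Y_2/s$ and $Y_2/ss_2^j$. By \eqref{frobenius}, replacing the first curve by the second amounts to inserting $\sum_\psi c_\psi^{2g'-2g}\ee_\psi$ at a new puncture. By Lemma \ref{count_Y} the trace of $(\gamma^j,s)$ on $V_\chi$ is therefore $c^{2g'-2g}$ times the trace of $s$. The same holds for $V_{\chi'}$ with the same factor. So $V_\chi/V_{\chi'}$, restricted to $\langle\gamma\rangle\times A$, is inflated from $A$, and $\lambda(\gamma)=0$.

The kernel of $w$ on the second factor of \eqref{quotient} consists of the tuples in $\Gamma_E^{m_0}$ with trivial product in $\Gamma_E^{\mathrm{ab}}$. As $m_0\ge3$, it is topologically generated by tuples whose only non-trivial entries are some $\tau$ and $\tau^{-1}$. Permuting the $t_i$ preserves the family and hence preserves $\lambda$, while a transposition inverts such a tuple. Since $\ell$ is odd, $\lambda$ vanishes on it.
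\end{proof}

Let $\mathcal C$ be the $A$-cover of $\PP^1$ given by
$$y^m=(x-1)\prod_{1\ne\zeta\in\mu_{m_0}}(x-\zeta)^{b^{n-1}}.$$
The right hand side is monic of degree $-mr$. So the fibre $\Sigma$ over $\infty$ is unramified and consists of points rational over $\QQ(\mu_m)$. The absolute Galois group of $\QQ(\mu_{em})$ acts on torsors on $\mathcal C_{\overline\QQ}\setminus\Sigma$, and we let
$$\beta=\lambda_{V_\chi(\mathcal C)}-\lambda_{V_{\chi'}(\mathcal C)}.$$
The dimensions are powers of $c$ by \eqref{frobenius}, so this is defined.

\begin{prop}\label{local}
There is a power $M$ of $\ell$, independent of $m$, such that if $\tau$ lies in the inertia group of $E$ and acts on the Lubin--Tate module by $\zeta\in\mu_m$ then
$$M\beta(\tau)=M\lambda_{U(\rho_F)}(\zeta^r).$$
\end{prop}

\begin{proof}
Let $C$ be the tilt of a completed algebraic closure of $E$. Let $t$ be a section of $\NN$ vanishing at the canonical point, so that $\tau t=\zeta t$, and let $x_\infty$ be the image of this point in $X$. The element $\tau$ has finite order on the completed Lubin--Tate extension, so its fixed field there is perfectoid. Hence $x_\infty$ has a $\tau$-invariant primitive equation $\xi\in W(\OO_C)$.

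Let $x_0$ be the $\tau$-fixed point $\xi=p^{j_0}$. As $j_0\to\infty$ the element of $\Gamma_F^{\mathrm{ab}}$ defined by $\tau$ at $x_0$ converges to the one defined at $x_\infty$. The latter corresponds to the norm of $\zeta$ and is killed by $m_0$. We fix $j_0$ so large that $m_0\lambda_0(\tau)=0$.

Write $\mu_{m_0}=\{\zeta_1,\dots,\zeta_{m_0}\}$ with $\zeta_{m_0}=1$. For large $j$ choose sections $t_i$ vanishing above the $\tau$-fixed points $\xi=p^j\zeta_i$, such that $t_i\to t$ for $i<m_0$ and $t_{m_0}\to\sigma t$ as $j\to\infty$. Then $\tau t_i=u_it_i$, where $u_i\to\zeta$ for $i<m_0$ and $u_{m_0}\to\sigma\zeta$. So there is $(u_i,w)\in J$ with $w\to\zeta$, and $\gamma=(u_i,w)^{-1}\circ\tau$ is an automorphism of our point of $[\mathcal P/J]$. The element $(1,\zeta)^{-1}$ of $J$ is the deck transformation $\zeta^r$. Hence Proposition \ref{factor} gives, for large $j$,
$$\lambda(\gamma)=\lambda_0(\tau)+\lambda_{U(\rho_F)}(\zeta^r).$$

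By \eqref{cover} the cover degenerates to $A\times X$ joined to $\mathcal C$ along the fibre over $\infty$, where $x=\xi/p^j$. In the limit $\gamma$ preserves the section $y=t^{-r}$. So it fixes the nodes, and it acts on $\mathcal C$ as the Galois element $\tau$. Choose $M$ divisible by $m_0$ and by the order of every $\ell$-element in the permutation groups of framed $G$-torsors and $G'$-torsors on $X\setminus\{x_0,x_\infty\}$. The sizes of these sets do not depend on $m$.

Then $\gamma^M$ acts trivially on the torsors on each copy of $X$. By \eqref{glue} and \eqref{fusion} such a copy, with $\ee_\chi$ at $x_0$, contributes $a_F(\chi)c^2\,\ee_\chi$ at its node. Lemma \ref{traces} shows that on $\langle\gamma^M\rangle\times A$ the element $V_\chi$ is the product of $V_\chi(\mathcal C)$ and a unit inflated from $A$. The same holds for $\chi'$, so $M\lambda(\gamma)=M\beta(\tau)$.
\end{proof}

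\subsection{The product formula}

\begin{thm}\label{defect}
We have $\alpha_p(\chi)=d_p(\chi)$ for every prime $p$.
\end{thm}

\begin{proof}
Let $K=\QQ(\mu_{em_0})$, where $m_0\ge\ell$ is so large that $\mu_{\ell^\infty}(K_v)=\mu_{m_0}$ for all $v\mid\ell e$. Let $\varrho=\prod_{v\mid\ell e}\rho_{K_v}$. By Proposition \ref{exponent} it is a root of unity times
$$\prod_{p\mid e}p^{[K:\QQ](\alpha_p(\chi)-d_p(\chi))},$$
so it is enough to show that $\varrho$ is a root of unity.

Let $m>m_0$ and let $\zeta$ generate $\mu_m$. Each $v\mid\ell e$ has a unique extension to $K(\mu_m)$. At all other finite places $(\mathcal C,\Sigma)$ has good reduction and $|G|$ is invertible, so $\beta$ is unramified there by Grothendieck's specialisation theorem. Artin reciprocity for the global element $\zeta$, together with Proposition \ref{local}, gives
$$0=\sum_{v\mid\ell e}M\lambda_{U(\rho_{K_v})}(\zeta^r)=M\lambda_{U(\varrho)}(\zeta^r),$$
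with $M$ independent of $m$. Hence $D_{U(\varrho)}(\zeta^{rM})=0$. A faithful character $\psi$ of $A$ has multiplicity $(\varrho^m-\varrho^{m/\ell})/m$ in $U(\varrho)$, and $\psi(\zeta^r)$ has order $m$. Looking at the coefficient of $[\psi]$ we obtain
$$M(\varrho^m-\varrho^{m/\ell})\equiv0\pmod{m^2}.$$
If $\varrho$ is not a root of unity then the $\ell$-adic valuation of the left hand side is that of $m$ plus a constant. This is impossible for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_B}]
The roots of unity in $\QQ(\mu_e)$ have order dividing $2e$. So Lemma \ref{kummer}, Proposition \ref{exponent} and Theorem \ref{defect} give $a_F(\chi)=p^{[F:\Qp]d_p(\chi)}$, and we conclude by \eqref{fusion}.
\end{proof}

\section{Divisibility}\label{sec_div}

In this section we prove Theorem \ref{intro_C}. A quantity is called \emph{bounded} if it is bounded in terms of $F$, $H$ and $b$, independently of $N$. Let $\DD$ be the punctured open unit disc over $C$, with Lubin--Tate coordinate $z$. Finite \'etale covers of open subsets of $X_C$ are the same as $F^\times$-equivariant covers of their preimages in the perfection of $\DD$. Perfection does not affect such covers, and we regard $\DD$ as a Berkovich curve. Its \emph{skeleton} consists of the Gauss points $\eta_r$ of the circles $v(z)=r$.

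\subsection{A symmetric configuration}
By Theorem \ref{hurwitz} we are free to choose $C$ and the points. Let $\nu=q^{1/N}$ and let $K_0=k(\!(t^{\mathbb R})\!)$ be the field of Hahn series. Let $K$ be the completed perfection of $K_0(z_1,\dots,z_N)$ for the Gauss valuation with $v(z_j)=\nu^j$, and let $C$ be its completed algebraic closure. Define $z_j$ for all $j\in\ZZ$ by $z_{j+N}=z_j^q$, and let $x_j=x_{j+N}$ be the image of $z_j$ in $X_C$.

Let $\Pi$ be the group of isometric automorphisms of $C$ over $K_0$, which are trivial on the residue field and send each $z_j$ into its orbit under $1+\pi\OO_F$. It is an extension of $(1+\pi\OO_F)^N$ by the inertia group of $K$. The latter is pro-$p$, because the value group is divisible. So all finite quotients of $\Pi$ are $p$-groups. The group $\Pi$ fixes the $x_j$ and the skeleton.

The substitution $t^r\mapsto t^{\nu r}$, $z_j\mapsto z_{j+1}$ extends to a $k$-linear automorphism $\theta$ of $C$, which multiplies $v$ by $\nu$ and normalises $\Pi$. Both $\Pi$ and $\theta$ act on the finite set of torsors counted in Theorem \ref{intro_C}. For some $j$ prime to $p$, the group generated by $\Pi$ and $\theta^j$ acts through a $p$-group. It is enough to show that for large $N$ it has no orbit of size at most $p^b$. Suppose that $T$ lies in such an orbit.

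Let $\Tt$ be the pullback of $T$ to $\DD\setminus\bigcup_jF^\times z_j$, and let $H_0\subset H$ be the stabiliser of one of its components. The groups $H$ and $F^\times$ commute and both act transitively on the components. So $H_0$ is normal and $H/H_0$ is abelian.

\begin{lem}\label{periodic}
The following hold:
\begin{enumerate}
\item $H_0$ normalises no non-trivial $p$-subgroup of $H$;
\item there is a bounded $\kappa$, such that the components of $\Tt$ remain connected over every annulus $r<v(z)<\nu^\kappa r$.
\end{enumerate}
\end{lem}

\begin{proof}
If $H_0$ normalises a $p$-group $Q$ then $[Q,H_0]\subset Q\cap H_0\subset O_p(H_0)=1$. The normal subgroup $C_H(H_0)$ is nilpotent, since its commutator subgroup lies in $Z(H_0)$. As $O_p(H)=1$ it is a $p'$-group, and so $Q=1$.

The stabiliser of $T$ meets $\Pi\theta^i$ for some $i\equiv p^b\pmod N$, and $\pi\in F^\times$ multiplies $v(z)$ by $\nu^N$. So $\Tt$ is preserved by a homeomorphism multiplying $v(z)$ by $\nu^{p^b}$. Let $h_i$ be the order of the monodromy group over $1<v(z)<\nu^{ip^b}$. These numbers increase with $i$, so $h_i=h_{i+1}$ for some $2\le i\le|H|+1$. A component over the $i$-th annulus then extends, with the same degree, over its next translate in either direction. By induction it extends over all of $\DD$. Thus $h_i=|H_0|$, and we may take $\kappa=(i+1)p^b$.
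\end{proof}

We call the annuli in (2) \emph{short}.

\subsection{Distances and radii of convergence}
Let $0\ne w\in\mm_C$ and let $\pi-[a]$ be the equation of the corresponding point. On the circle $v(z)=v(w)$ put $\delta_w=v(\pi-[a])-v(a)$. This function is positive exactly over the open residue disc of the point. We have
\begin{equation}\label{delta}
\delta_w(z)=\int_{\OO_F}\bigl(v(w-[\gamma](z))-v(w)\bigr)\,d\gamma.
\end{equation}
Indeed, on this circle $\pi-[a]$ is a unit multiple of the twisted Teichm\"uller lift $\lim_n[\pi^n]([w^{1/q^n}])$ of \cite{FF}. Factor $[\pi^n]$ over the torsion points in the untilt given by $z$. Modulo $\pi$ the factors are the elements $(w-[\gamma](z))^{1/q^n}$ with $\gamma\in\OO_F/\pi^n$, and \eqref{delta} follows.

We record three consequences. For $d>0$ the set $\delta_w\ge d$ is a finite union of closed discs, permuted transitively by $\OO_F^\times$. If $0<v(z-w)-v(w)\le(q-1)v(w)$ then $\delta_w(z)=(v(z-w)-v(w))/q$. Finally, given $D$ and large $n$,
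\begin{equation}\label{harmonic}
\delta_w=q^{-n}v(g_n),\qquad g_n(z)=\prod_{\gamma\in(\OO_F/\pi^n)^\times}\frac{z-[\gamma](w)}{w},
\end{equation}
wherever either side is at most $D$. So $\delta_w$ is harmonic where it is positive and finite, and the sum of its slopes across a level set is less than $1$. We write $\delta_j$ for $\delta_{z_j}$.

\begin{lem}\label{hartogs}
Let $Z$ be a reduced affinoid over $C$ and let $g\in C[s]$ be non-constant. Let $\Omega\subset Z\times\mathbb A^1$ be an affinoid domain with fibres $\{v(g)\ge d_y\}$, $y\in Z$. Suppose we are given a finite \'etale cover of $\Omega$ with a section along $g=0$. Then there are finite sets $\mathcal F_n\subset\OO(Z)$ such that, for $d\ge d_y$, the following hold:
\begin{enumerate}
\item if the section extends over $\{y\}\times\{v(g)\ge d\}$ then $\log|f(y)|\le nd+O(1)$ for $f\in\mathcal F_n$, with a constant independent of $y$ and $n$;
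\item this bound implies that the section extends over $\{y\}\times\{v(g)\ge d'\}$ for every $d'>d$.
\end{enumerate}
In $(2)$ one may replace $y$ by an affinoid domain on which the bound holds.
\end{lem}

\begin{proof}
Choose finitely many generators of norm at most $1$ for the algebra of the cover. The section extends to the formal completion along $g=0$, where each generator becomes a series $\sum_n\sum_{i<\deg g}f_{n,i}s^ig^n$. Let $\mathcal F_n$ consist of the $f_{n,i}$. Part (1) is Cauchy's estimate. In (2) the series converge, and they satisfy the equations of the cover since they do so formally.
\end{proof}

\subsection{Moving one point}
We frame all torsors at a point defined over $K_0$ whose radius is not in $\nu^{\ZZ}$. The $\Pi$-orbit of the framed torsor $T$ has bounded size. Let $U_i\subset X_C$ be the open residue disc of $x_i$. If a framed torsor is isomorphic to $T$ outside $U_i$ and also outside $U_j$, with $x_i\ne x_j$, then the two isomorphisms agree on the connected overlap and glue. So for large $N$ there is an index $i$ such that
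\begin{equation}\label{pigeon}
\text{no other member of the orbit }\Pi T\text{ is isomorphic to }T\text{ outside }U_i.
\end{equation}
We fix this $i$, rescale $v$ so that $v(z_i)=1$, and write $U=U_i$ and $\delta=\delta_i$.

Let $C_0\subset C$ be the completed algebraic closure of the field generated by $K_0$ and the $z_j$ with $x_j\ne x_i$. We keep these points fixed and let $z_i$ vary over the circle $v(z)=1$. By Theorem \ref{hurwitz} the framed torsors form a finite \'etale cover $\mathcal W$ of this circle, which is an affinoid curve over $C_0$. The point $T\in\mathcal W(C)$ lies over the Gauss point, so it reduces to a generic point of the canonical reduction of $\mathcal W$, which is a smooth point. Hence its formal fibre $S\subset\mathcal W_C$ is an open unit disc \cite[Proposition 2.2]{BL}, finite \'etale over the residue disc of $z_i$. Choose a coordinate $s$ on $S$ vanishing at $T$, and let $S[d]=\{v(s)\ge d\}$. Let $\TT$ be the universal torsor, with fibres $T_s$.

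\begin{lem}\label{orbit}
If $s\in S(C)$ lies over $x_i$ then $T_s\in\Pi T$.
\end{lem}

\begin{proof}
The points $0$ and $s$ define two embeddings into $C$ of the completed residue field of the same Berkovich point of $\mathcal W$. They induce the same map on residue fields. So they differ by an automorphism of $C$ over $C_0$, which can be chosen trivial on the residue field. It sends $z_i$ to the image of $s$, which is $[\gamma](z_i)$ for some $\gamma\in1+\pi\OO_F$. Hence it lies in $\Pi$.
\end{proof}

Let $\mathcal W_U$ be the component through $T$ of the space of framed torsors with $x_i$ varying in $U$. The disc $S$ is a component of its pullback along the Lubin--Tate torsor, and so maps onto it. By the lemma, $\mathcal W_U\to U$ and the map from $S$ to the residue disc of $z_i$ have bounded degree. In particular, $S[d]$ maps onto a disc $v(z-z_i)\ge1+d'$, where $d'\ge d$ and $d'/d$ is bounded.

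Let $y\in\Tt$ be a point which the moving branch point avoids over $S[d]$. Then $\TT$ restricts to an $H$-torsor on $\{y\}\times S[d]$, with the tautological point $y$ over $s=0$. Let $P_y(d)\subset H$ be the stabiliser of the component through this point. Moving $y$ by an element of $H$ conjugates $P_y(d)$.

\begin{lem}\label{Py}
Let $y$ lie over $z$ with $q^{-1}<v(z)<q$.
\begin{enumerate}
\item There is a bounded $d_0\ge1$ such that $P_y(d_0)=1$ unless $\delta(z)>1/2q$.
\item If $z$ lies on the skeleton then $P_y(d)$ is a $p$-group for all $d>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend scalars to an algebraically closed field over $\mathcal H(y)$. In (1) the fibre of $\TT$ at $z$ is a torsor on the part of $\mathcal W_U$ over the disc $\delta\ge1$. It is thus a cover of this disc of bounded degree. By Lemma \ref{neck} it splits over a smaller disc of bounded depth, which contains the image of $S[d_0]$ for a bounded $d_0$.

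In (2) the point $z$ is a Gauss point over $C$. Hence $z_i$ is still a Gauss point over the completed algebraic closure $C_1$ of $C_0(z)$. The fibre of $\TT$ at $z$ is a torsor on $\mathcal W_{C_1}$ with finitely many residue discs removed, and $S$ is the formal fibre of a geometric generic point of the reduction. The stabiliser of a component over $S$ is therefore an inertia group at a Gauss point. It is a $p$-group, as the value group is divisible.
\end{proof}

\begin{prop}\label{invisible}
Let $0<\varepsilon<1$. If $N$ is large then over $X_C\setminus U$ the family of framed torsors $T_s$, $s\in S[2\varepsilon]$, is constant.
\end{prop}

\begin{proof}
Let $V$ be the annulus $q^{-2/3}\le v(z)\le q^{2/3}$, from which we remove the set $\delta>1/2q$ and the sets $\delta_j>D$ for $j\ne i$. Here $D$ is large depending on $N$. Let $Z=\Tt|_V$. The torsor $\TT$ is \'etale over the affinoid
$$\Omega=\{(y,s)\in Z\times S: v(s)\ge\varepsilon/2+\max(0,v(1-(z/z_i)^{q-1}))\}.$$
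For a subgroup $Q\subset H$ we apply Lemma \ref{hartogs} to $\TT/Q$, with $g=s$ and the tautological section. This section extends over $\{y\}\times S[d]$ if and only if $P_y(d)\subset Q$. For large $n$ and $f\in\mathcal F_n$ let $h=\max(0,n^{-1}\log|f|)$. By the slope formula \cite{BPR}, $h$ is piecewise linear and subharmonic on the interior of $Z$. By Lemma \ref{Py}(1) we have $h\le d_0+1$. We claim that for large $N$
\begin{equation}\label{sheets}
|h(y)-h(y')|\le\varepsilon/4
\end{equation}
whenever $y$ and $y'$ lie in the same component of $\Tt$, over a point $\eta_r$ with $q^{-1/2}\le r\le q^{1/2}$.

We first bound lengths of paths. Consider a short annulus in our range of radii, which avoids the radius $1$. Take two points in the same component of $\Tt$ over a point of its skeleton. By Lemma \ref{periodic}(2) they are joined by a path over this annulus. By Lemma \ref{neck} there is a bounded $d_1$ such that $T$ is Kummer on each punctured disc $\delta_j\ge d_1$. The same lemma shows that $T$ is trivial on every disc outside these, whose Gauss point is at a sufficiently large bounded distance from the skeleton. Excursions of the path into discs of the second kind can be deleted. Excursions into discs of the first kind can be kept at bounded distance from the skeleton, because the Kummer covers there are base changes of finitely many fixed examples over the completed algebraic closure of $k(\!(z_j)\!)$. So the path lies over a finite tree of bounded diameter. In the preimage of this tree our two points are joined by at most $|H|$ lifts of paths that go out along a geodesic and return. Lifting does not increase length. Hence they are joined over the short annulus by a path of bounded length, say at most $\Delta$.

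Next we bound the energy of $h$. Choose a piecewise linear function $\phi:V\to[0,1]$ which vanishes on the Shilov boundary. We require that $\phi=1$ on the segment $q^{-3/5}\le r\le q^{3/5}$ of the skeleton, and at all points within distance $\Delta$ of it that do not lie over $U$. Cutting off at the two ends and in the $q-1$ residue discs over $U$ costs a bounded amount of $\int(\phi')^2$. Near the other branch points we take $\phi$ affine in $\delta_j$, and by \eqref{harmonic} the cost tends to $0$ as $D\to\infty$. So $\int_V(\phi')^2$ is bounded, and pulling back to $Z$ multiplies it by $|H|$. Integrating the subharmonicity of $h$ against $\phi^2h$ and using Cauchy--Schwarz gives
$$\int_Z\phi^2(h')^2\le4\int_Zh^2(\phi')^2\le\mathcal E,$$
where $\mathcal E$ is bounded.

Now take $l$ disjoint short annuli avoiding the radius $1$, within distance $O(l/N)$ of $\eta_r$. Over one of them the integral of $\phi^2(h')^2$ is at most $\mathcal E/l$. Lift the segment from $\eta_r$ to this annulus, starting at $y$ and at $y'$, and join the two endpoints as above. By Cauchy--Schwarz
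$$|h(y)-h(y')|\le O\bigl(\sqrt{\mathcal El/N}\bigr)+\sqrt{\mathcal E\Delta/l}.$$
Choosing first $l$ and then $N$ large proves \eqref{sheets}.

Let $y$ be as in the claim and take $Q=P_y(\varepsilon/2)$, which is a $p$-group by Lemma \ref{Py}(2). Lemma \ref{hartogs} and \eqref{sheets} give $P_{y'}(\varepsilon)\subset Q$ for all $y'$ in the $H_0$-orbit of $y$. So the $H_0$-conjugates of $P_y(\varepsilon)$ generate a $p$-group, and $P_y(\varepsilon)=1$ by Lemma \ref{periodic}(1).

Finally take $Q=1$. Then $h\le\varepsilon+O(1/n)$ over the skeleton for $q^{-1/2}\le r\le q^{1/2}$. By the maximum principle the same bound holds on the adjacent residue discs without branch points. On those containing a point over $x_j\ne x_i$ it holds with the additional term $(d_0+1)\delta_j/D$. As $D$ is arbitrarily large, Lemma \ref{hartogs} shows that the tautological section extends over $S[2\varepsilon]$ on the whole of this annulus outside the preimage of $U$. This identifies the pullback of $T_s$ with $\Tt$ there. The identification is the unique one extending the identity at $s=0$. So it is compatible with $H$, with $F^\times$ and with the framing, and it descends to $X_C\setminus U$.
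\end{proof}

\subsection{The contradiction}
The image of $S[2\varepsilon]$ in $U$ is a disc $\delta\ge\varepsilon'$, where $\varepsilon'/\varepsilon$ is bounded. We fix $\varepsilon$, independently of $N$, so that $\varepsilon'<1/8$. We then take $N$ so large that Proposition \ref{invisible} applies.

\begin{proof}[Proof of Theorem \ref{intro_C}]
The disc $S[2\varepsilon]$ maps onto the component through $T$ of the part of $\mathcal W_U$ over $\delta\ge\varepsilon'$. By Lemma \ref{orbit}, Proposition \ref{invisible} and \eqref{pigeon}, the fibre of this component over $x_i$ consists of $T$ alone. So the component has degree one. We obtain a family of framed torsors $T_{x'}$, parameterised by the points $x'$ of the disc $\delta\ge\varepsilon'$ of $X_C$ itself, which is constant outside $U$.

Let $Z$ be the part of $\Tt$ over $\{v(z)=1,\ \delta(z)\le D\}$. Let $z'$ be the Lubin--Tate coordinate of $x'$. We apply Lemma \ref{hartogs} to our family over
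$$\Omega=\{(y,z'):\delta(z')\ge\delta(z)+\varepsilon'\}.$$
Here $g=g_n(z')$ is as in \eqref{harmonic}, with $n$ large, and we use the tautological section along its zeros, all of which lie over $x_i$.

The Shilov boundary of $Z$ lies over $\eta_1$ and over $\delta=D$. Over $\eta_1$ the section extends to $\delta(z')\ge\varepsilon'$, since the family is constant there. Over $\delta=D$ the fibre of $\Omega$ is the preimage of a disc of the curve, on which we have an $H$-torsor. By Lemma \ref{neck} the section extends there to $\delta(z')\ge D+\varepsilon'+L$, with $L$ independent of $D$. Since $\delta$ is harmonic, the maximum principle gives for $f\in\mathcal F_j$
$$\frac{\log|f|}{jq^n}\le\delta+\varepsilon'+\frac{L\delta}{D}+O(1/j)$$
on $Z$. Letting $D\to\infty$ we conclude that at every $y$ over $U$ the section extends to $\delta(z')\ge\delta(z)+2\varepsilon'$.

Choose $d$ so large that every torsor whose only branch point in $U$ lies in $\delta\ge d$ is Kummer on the corresponding punctured disc $\delta\ge d-1$. Let $\eta\in X_C$ be the Gauss point of the disc $\delta\ge d$, and let $x'$ be a classical point with $\delta(x')=d+1/4$. As $1/4>2\varepsilon'$, evaluating the section at a lift of $x'$ identifies $T$ and $T_{x'}$ at all points over $\eta$. By uniqueness this identification is equivariant, so the two torsors are isomorphic over $\mathcal H(\eta)$.

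Choose local equations $u$ and $u-[\gamma]$ of $x_i$ and $x'$, with $|u|_\eta=1$ and $v(\gamma)=1/4$. The residue field of $\mathcal H(\eta)$ is a rational function field in $\bar u$. The local monodromy has order divisible by $p$, so comparing splitting fields shows that $u$ and $u-[\gamma]$ generate the same subgroup modulo $p$-th powers. They have the same reduction $\bar u$, and hence $1-[\gamma]/u=(1+f)^p$ for some $f\in\mathcal H(\eta)$. On our circle $v(p)\ge v(\pi)=(q-1)/q>1/4$. Therefore $f^p$ is the dominant term of $(1+f)^p-1$, and $f/[\gamma^{1/p}]$ reduces to a $p$-th root of $-1/\bar u$. This is a contradiction.
\end{proof}

\section{Blocks}\label{sec_blocks}

We now deduce Theorem \ref{intro_A}, following the pattern of \cite[Section 3]{openai}. Let $\overline\ZZ_p$ be the ring of integers of $\overline\QQ_p$. For a block $B$ let $e_B$ be its idempotent and let $\bar\omega_B$ be its central character, with values in $k$. We use the standard facts on defect classes and Brauer's first main theorem from \cite[Chapter 4]{navarro}.

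\begin{lem}\label{singular}
If $B$ has positive defect then there is $z\in Z(\overline\ZZ_p[G])$, supported on $p$-singular elements, with $\bar\omega_B(z)=1$ and $\bar\omega_{B'}(z)=0$ for all other blocks $B'$.
\end{lem}

\begin{proof}
Let $D$ be a defect group, let $G_1=N_G(D)$ and let $B_1$ be the Brauer correspondent. There is a $p$-regular class $\mathcal L$ of $G_1$ with defect group $D$ and $\bar\omega_{B_1}(\widehat{\mathcal L})\ne0$. Let $y\in\mathcal L$, let $1\ne x\in Z(D)$, and let $\mathcal L'$ be the class of $xy$ in $G_1$. It also has defect group $D$. The map $\mathcal L'\to\mathcal L$ taking $p'$-parts has fibres of size $[C_{G_1}(y):C_{G_1}(xy)]$, which is prime to $p$. As $D$ acts trivially on simple $k[G_1]$-modules, it follows that $\bar\omega_{B_1}(\widehat{\mathcal L'})\ne0$.

The class $\mathcal K$ of $xy$ in $G$ satisfies $\mathcal K\cap C_G(D)=\mathcal L'$, so $\bar\omega_B(\widehat{\mathcal K})\ne0$. By block orthogonality, multiplication by $e_B$ preserves the span of the $p$-singular class sums. We take $z$ to be a unit multiple of $e_B\widehat{\mathcal K}$.
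\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_A}]
Let $F$ be as in Theorem \ref{intro_B} with $e=|G|$, so that the theorem applies to all subgroups of $G$. Let $z$ be as in Lemma \ref{singular} and let $z_{\mathbf P}$ be its truncation to $G_{\mathbf P}$. For a power $N$ of $p$ consider
$$S_N=\sum_{\mathbf P}(-1)^{|\mathbf P|}\sum_{\psi\in\Irr(G_{\mathbf P})}p^{[F:\Qp]d_p(\psi)}\,\omega_\psi(z_{\mathbf P})^N,$$
where $\mathbf P$ runs over conjugacy classes of $p$-chains. Block induction from $G_{\mathbf P}$ to $G$ is always defined \cite[Lemma 3.2]{KR}. So $\omega_\psi(z_{\mathbf P})$ reduces to $1$ if the block of $\psi$ induces to $B$, and to $0$ otherwise. Hence, as $N\to\infty$, the numbers $S_N$ converge $p$-adically to
\begin{equation}\label{limit}
\sum_{d\ge0}p^{[F:\Qp]d}\sum_{\mathbf P}(-1)^{|\mathbf P|}k_d(G_{\mathbf P},B).
\end{equation}

On the other hand, by Theorem \ref{intro_B} the inner sum in $S_N$ is $Z_X(z_{\mathbf P},\dots,z_{\mathbf P})$ for the group $G_{\mathbf P}$. Write it as a sum over homomorphisms $\rho$ from the fundamental group of $X\setminus\{x_1,\dots,x_N\}$, and replace conjugacy classes of chains by all chains. This gives
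$$S_N=\frac1{|G|}\sum_{\rho}\Bigl(\prod_{j=1}^Nz(g_j(\rho))\Bigr)\sum_{\mathbf P:\ \operatorname{im}\rho\subset G_{\mathbf P}}(-1)^{|\mathbf P|},$$
where $\rho$ now runs over homomorphisms to $G$. Let $H$ be the image of $\rho$. Up to sign, the last sum is the reduced Euler characteristic of the poset of non-trivial $p$-subgroups normalised by $H$. If $O_p(H)\ne1$ then this poset is contractible, by Quillen's contraction $Q\le QO_p(H)\ge O_p(H)$, and the sum vanishes.

So only subgroups $H$ with $O_p(H)=1$ contribute. The contribution of such an $H$ is a constant, independent of $N$, times $\sum_T\prod_jz(g_j(T))$, where $T$ runs over connected $H$-torsors. The product lies in $\overline\ZZ_p$, depends only on the multiset of local monodromies, and vanishes unless they are all $p$-singular. Theorem \ref{intro_C} thus implies that $S_N\to0$.

We conclude that \eqref{limit} vanishes. It is a polynomial in $p^{[F:\Qp]}$, and $[F:\Qp]$ can be taken arbitrarily large. Hence all its coefficients are zero.
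\end{proof}

\end{document}
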